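\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{On sets defining many four-point circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\baselineskip=17pt


\begin{abstract}
Let $S$ be an arbitrary set of $n$ points in the real plane. We prove that, with at most $\epsilon n^3$ exceptions, a circle through four points of $S$ meets $S$ where it meets a bicircular quartic, each component of which contains $\Omega_{\epsilon}(n)$ points of $S$. Thus, if a positive proportion of the triples of $S$ are concyclic with a fourth point, then a positive proportion of $S$ lies on a curve of degree at most four. Earlier structure theorems required almost all triples to have this property, or assumed that $S$ lies on a curve of bounded degree. We deduce that if no circle, line or irreducible bicircular quartic contains more than $xn$ points of $S$, where $x\leqslant\frac12$, then $S$ spans at least $((1-x)(1-2x)-o(1))\binom n3$ ordinary circles. This is sharp whenever $1/x$ is an integer.
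\end{abstract}

\maketitle

\section{Introduction}

The starting point of this article is the work of Ball \cite{Ball} on sets spanning few ordinary planes, and its consequence for circles. Given a set $S$ of $n$ points in the real plane, a circle is {\em ordinary} if it contains exactly three points of $S$. Ball proves that if there are fewer than $Kn^2$ ordinary circles, where $K=o(n^{1/7})$, then a curve of degree at most four contains all but $O(K)$ points of $S$. For smaller $K$ the sets are classified by Lin et al.\ \cite{LMMSSZ} and by Lin and Swanepoel \cite{LS}.

These theorems descend from that of Green and Tao \cite{GT} on ordinary lines and rest on Euler's formula. They need almost every triple of $S$ to be concyclic with a fourth point. Here we ask what happens if only a positive proportion of the triples, however small, have this property. Raz, Sharir and de Zeeuw \cite{RSZ} answered the question for sets which are assumed to lie on a curve of bounded degree. The corresponding question for lines is a conjecture of Elekes, that a large set with $\delta n^2$ three-point lines has ten points on a cubic, see \cite{ES} and \cite{Sol}. We answer the question for circles with no hypothesis on $S$.

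We count lines as circles, so that circles are the stereographic images of plane sections of the sphere. By a {\em quartic} we mean an irreducible curve of degree four which is the intersection of two quadrics or, in the plane, the stereographic image of such a curve on the sphere. These images are the irreducible bicircular quartics other than circles, in the sense of \cite{LMMSSZ}. They include the ellipses and the irreducible circular cubics.

\begin{theorem} \label{main}
For every $\epsilon>0$ there is an $\alpha>0$ such that the following holds for $n$ sufficiently large. Let $S$ be a set of $n$ points in the real plane. With at most $\epsilon n^3$ exceptions, a circle incident with at least four points of $S$ is incident with exactly four, and one of the following holds.
\begin{enumerate}
\item[(i)] The four points lie on a quartic containing at least $\alpha n$ points of $S$.
\item[(ii)] Two of the points lie on a second circle and two on a third circle, each of which contains at least $\alpha n$ points of $S$.
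\end{enumerate}
\end{theorem}

Only $O(1/\alpha)$ circles and quartics can contain $\alpha n$ points, so a bounded number of curves accounts for all but $\epsilon n^3$ of the four-point circles. The analogous statement for lines is false. A square grid spans $\Omega(n^2)$ three-point lines and has only $O(\sqrt n)$ points on any cubic.

Theorem~\ref{main} gives the following sharp bound on the number of ordinary circles.

\begin{theorem} \label{sharp}
Let $0<x\leqslant\frac12$ and let $S$ be a set of $n$ points in the real plane, with at most $xn$ points on any circle or quartic. Then $S$ spans at least
$$
\big((1-x)(1-2x)-o(1)\big)\binom n3
$$
ordinary circles. This is best possible if $1/x$ is an integer.
\end{theorem}

In particular, if at least $\delta\binom n3$ triples are concyclic with a fourth point and $n$ is large in terms of $\delta$, then some circle or quartic contains more than $\frac13\delta n$ points of $S$.

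By stereographic projection, Theorem~\ref{main} is the case of the following theorem in which $Q$ is a sphere.

\begin{theorem} \label{planes}
For every $\epsilon>0$ there is an $\alpha>0$ such that the following holds for $n$ sufficiently large. Let $S$ be a set of $n$ points on a non-singular quadric $Q$ of $\mathrm{PG}_3({\mathbb R})$, no two on a line of $Q$. With at most $\epsilon n^3$ exceptions, a plane incident with at least four points of $S$ is incident with exactly four. These lie on a quartic of $Q$, or two on each of two conics of $Q$, and each of these curves contains at least $\alpha n$ points of $S$.
\end{theorem}

The proof does not use Euler's formula. We cut the configuration into pieces of bounded size, as Solymosi does for lines in \cite{Sol0}. Since any given cross-ratio is rare, we may treat the cross-ratios in these pieces as transcendental. (A distinction between algebraic and transcendental cross-ratios also appears in the work of Laczkovich and Ruzsa \cite{LR} on similar copies of a pattern.) The inscribed angle theorem gives many multiplicative relations between the slopes of chords. If there is no quartic and no pair of circles, then a theorem of Guth and Katz \cite{GK} implies that no small set of chords is closed under these relations. We use this to show that certain ratios of slopes are units for every non-archimedean absolute value trivial on ${\mathbb Q}$. They are therefore algebraic, which leads to a contradiction. The argument uses compactness and gives no explicit dependence of $\alpha$ on $\epsilon$.

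\section{Quartics and concentric polygons} \label{examples}

Both cases of Theorem~\ref{main} occur. Four points $(2\cos\theta_i,\sin\theta_i)$ of an ellipse are concyclic if and only if $\theta_1+\cdots+\theta_4=0$ mod $2\pi$. Taking the multiples of $2\pi/n$ gives a set with $\frac1{24}n^3+O(n^2)$ circles of type (i). Further examples can be found in \cite{LMMSSZ}.

Now fix $k\geqslant2$, let $n=km$ and define
$$
S=\{ re^{2\pi i j/m} \ | \ r=1,\ldots,k,\ j=1,\ldots,m\}.
$$
This is a union of $k$ concentric regular polygons. Each of their circles contains $n/k$ points of $S$, and any other circle or quartic contains $O(k)$.

Suppose that $a$ and $b$ are on one polygon and $c$ is on another. The reflection interchanging $a$ and $b$ preserves $S$ and the circle through $a,b,c$. This circle therefore has a fourth point, unless $c$ is on the axis. So all but $O(n^2)$ ordinary circles meet three different polygons, and $S$ spans at most
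$$
\binom k3m^3+O(n^2)=\Big(1-\frac1k\Big)\Big(1-\frac2k\Big)\binom n3+O(n^2)
$$
ordinary circles. This proves the last assertion of Theorem~\ref{sharp}.

\section{Some lemmas on M\"obius transformations}

Let $Q$ be a non-singular quadric of $\mathrm{PG}_3({\mathbb C})$. We identify the points of the space with the non-zero $2\times2$ matrices, up to scalars, so that $Q$ consists of the matrices $(z,1)^T(w,1)$, where $z,w\in{\mathbb C}\cup\{\infty\}$. The lines of $Q$ are given by fixing $z$ or $w$, and the non-degenerate conics of $Q$ are the graphs of M\"obius transformations. For the sphere, $z$ is the stereographic coordinate and $w=\bar z$.

Call a finite subset $S$ of $Q$ {\em admissible} if no two of its points are on a line of $Q$. A {\em chord} is a line joining two points of $S$. It contains no further point of $Q$. We can apply M\"obius transformations to $z$ and $w$ separately, so we assume that the coordinates $z_p,w_p$ of each $p\in S$ are finite and non-zero.

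For distinct points of $S$ define
$$
\lambda_z(a,b,c,d)=\frac{(z_a-z_b)(z_c-z_d)}{(z_a-z_c)(z_b-z_d)},\qquad s_{ab}=\frac{w_a-w_b}{z_a-z_b},
$$
and define $\lambda_w$ in the same way as $\lambda_z$. Then
\begin{equation} \label{ratios}
\frac{\lambda_w}{\lambda_z}=\frac{s_{ab}s_{cd}}{s_{ac}s_{bd}},\qquad \frac{1-\lambda_w}{1-\lambda_z}=\frac{s_{ad}s_{bc}}{s_{ac}s_{bd}}.
\end{equation}
The four points are co-planar if and only if $\lambda_z=\lambda_w$, in which case
\begin{equation} \label{angles}
s_{ab}s_{cd}=s_{ac}s_{bd}=s_{ad}s_{bc}.
\end{equation}

We will use the following theorem of Solymosi and Tardos \cite{SoT}.

\begin{theorem} \label{rich}
Let $Z$ be a set of $n$ complex numbers and let $3\leqslant k\leqslant n$. There are $O(n^6/k^5)$ M\"obius transformations which map at least $k$ points of $Z$ into $Z$.
\end{theorem}

\begin{lemma} \label{rare}
An admissible set of $n$ points has $O(n^{17/6})$ quadruples with any given value of $\lambda_z$.
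\end{lemma}

\begin{proof}
The equation $\lambda_z(a,b,c,d)=\lambda$ says that $z_d$ is the image of $z_c$ under a M\"obius transformation, depending on $a$, $b$ and $\lambda$, whose fixed points are exactly $z_a$ and $z_b$. By Theorem~\ref{rich}, there are at most $kn^2+O(n^7/k^5)$ solutions. Take $k=n^{5/6}$.
\end{proof}

The next lemma is in the spirit of Elekes and Kir\'aly \cite{EK}.

\begin{lemma} \label{abelian}
Let $W,Z\subset{\mathbb C}$ have size at most $n$, where $n$ is large in terms of $\epsilon$. Let $X$ be a set of at least $\epsilon n$ M\"obius transformations, each mapping at least $\epsilon n$ points of $W$ into $Z$. Then $\Omega_\epsilon(n)$ elements of $X$, regarded as matrices, lie on a line of $\mathrm{PG}_3({\mathbb C})$.
\end{lemma}

\begin{proof}
Implied constants will depend on $\epsilon$. By Theorem~\ref{rich}, $|X|=O(n)$. By Cauchy--Schwarz, $\Omega(n^2)$ pairs $g,h\in X$ satisfy $|g(W)\cap h(W)|=\Omega(n)$. By Theorem~\ref{rich} again, $h^{-1}g$ takes $O(n)$ values on these pairs. Hence $h^{-1}g=h'^{-1}g'$ has $\Omega(n^3)$ solutions in $X$.

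By the non-commutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Tao}, a translate of an $O(1)$-approximate group contains $\Omega(n)$ elements of $X$. By \cite[Theorem 2.5]{BGT}, an $O(1)$-approximate subgroup of $\mathrm{PGL}_2({\mathbb C})\leqslant\mathrm{GL}_3({\mathbb C})$ is covered by $O(1)$ cosets of a nilpotent subgroup. A nilpotent subgroup of $\mathrm{PGL}_2({\mathbb C})$ has a subgroup of index at most two which is conjugate to a group of diagonal matrices or of unipotent triangular matrices. Every coset of such a group lies on a line.
\end{proof}

\section{Generic systems and their chords} \label{chords}

A {\em system} on an admissible set $S$ is a set $T$ of co-planar ordered quadruples of distinct points, no two of the quadruples lying in the same plane. Three points belong to at most one quadruple. So if $|S|\leqslant n$, then a chord belongs to at most $n$ quadruples and a point to at most $n^2$.

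The {\em cross-ratios of $T$} are the values of $\lambda_z$ at four distinct points of $S$, three of which belong to one quadruple of $T$. We call $T$ {\em generic} if all its cross-ratios are transcendental.

\begin{theorem} \label{weak} {\rm (Weak structure theorem)}
For every $\delta>0$ there are $\alpha>0$ and $n_0$ with the following property. If $n\geqslant n_0$ and $T$ is a generic system of at least $\delta n^3$ quadruples on an admissible set of at most $n$ points, then some quadric other than $Q$ contains at least $\alpha n^3$ quadruples of $T$.
\end{theorem}

The proof occupies Sections~\ref{chords} to \ref{weakproof}. Suppose that for some $\delta$ there is a sequence of counterexamples with $n\to\infty$ and $\alpha\to0$. Using a random partition and decreasing $\delta$, we can assume that $T\subseteq A\times B\times C\times D$, where $A,B,C,D$ partition $S$.

We pass to an ultraproduct of this sequence and keep the same notation. Sets, functions and algebraic objects are internal unless they are defined by a measure-theoretic limit, and statements about finite configurations apply to them by transfer. The constants $\beta,\gamma,\epsilon,\eta,\theta$ are ordinary positive real numbers, and $o(n^k)$ denotes an infinitesimal multiple of $n^k$.

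Let $\mu$ and $\tau$ be the Loeb measures on $S$ and $T$ given by dividing cardinalities by $n$ and $n^3$ respectively, see for example \cite{ElSz}. Every null set is contained in an internal null set, and every measurable set contains internal sets of nearly the same measure. We have $\tau(T)>0$, and
\begin{equation} \label{noquadric}
\text{a quadric other than $Q$ contains only a null set of quadruples.}
\end{equation}

We will often use the following observation. For any partition of $S$, at most $\theta n^3$ quadruples have two points in a common part of size at most $\theta n$, and there are at most $1/\theta$ larger parts.

Two chords of a quadruple are {\em opposite} if they have no end in common.

\begin{lemma} \label{prune}
After removing a null set from $T$, the following hold.
\begin{enumerate}
\item[(i)] Each point of the space lies on two opposite chords of only $o(n^2)$ quadruples.
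\item[(ii)] Each non-singular quadric contains two opposite chords of only $o(n^2)$ quadruples.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By symmetry it is enough to consider the chords $ab$ and $cd$. Let $X_\epsilon$ be the set of points $x$ which equal $ab\cap cd$ for at least $\epsilon n^2$ quadruples. Such a point is not on $Q$, so it is an invertible matrix. It is a linear combination of $(z_a,1)^T(w_a,1)$ and $(z_b,1)^T(w_b,1)$, so as a M\"obius transformation it maps $-1/w_a$ to $z_b$. Each point of $S$ is on at most one chord through $x$. Hence $x$ arises from at most $n^2$ quadruples, and from at least $\epsilon n$ different points $a$.

Suppose that $|X_\epsilon|$ is not $o(n)$. By Lemma~\ref{abelian}, there is a line $\ell$ containing $ab\cap cd$ for a set of quadruples of positive measure. For these, $a$ and $b$ lie in a common plane through $\ell$, and so do $c$ and $d$. The planes through $\ell$ partition $S\setminus\ell$, and $|S\cap\ell|\leqslant2$. By the observation above, a set of quadruples of positive measure lies in the union of two planes, contradicting (\ref{noquadric}).

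So the quadruples with $ab\cap cd\in X_\epsilon$ form a null set. We remove these for $\epsilon=1,\frac12,\frac13,\ldots$

(ii) Call an irreducible curve of degree at most four {\em heavy} if it contains a subset of $S$ of positive measure. Two such curves share at most $16$ points, so there are countably many. By (\ref{noquadric}), the quadruples lying in the union of the heavy components of $Q\cap Q'$, for some quadric $Q'\neq Q$, form a null set. We remove them.

Let $Q'$ be a non-singular quadric containing a chord, so that $Q'\neq Q$. A remaining quadruple with two opposite chords on $Q'$ has a point on a component of $Q\cap Q'$ which is not heavy. There are $o(n)$ such points, each is on two lines of $Q'$, and each chord belongs to at most $n$ quadruples.
\end{proof}

We assume from now on that $T$ satisfies (i) and (ii). The following is the form given by Koll\'ar \cite{Kollar} to a theorem of Guth and Katz \cite{GK}.

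\begin{theorem} \label{GK}
Consider $m$ lines in ${\mathbb C}^3$, with at most $k\sqrt m$ in any plane and at most $2k\sqrt m$ in any quadric. Then at most $(29.1+\frac12k)m^{3/2}$ points lie on two or more of the lines.
\end{theorem}

The next two lemmas hold equally for the other two pairs of opposite chords.

\begin{lemma} \label{expand}
Let $U$ be a non-empty subset of $T$ and let $E$ be the set of chords $ab$ and $cd$ of its quadruples. If $|U|\geqslant\beta n|E|$ then $\tau(U)\geqslant2^{-10}\beta^3$.
\end{lemma}

\begin{proof}
Let $m=|E|$. Choose an infinitesimal $\xi\geqslant1/n$ such that the numbers in Lemma~\ref{prune} are at most $\xi^2n^2$. In the dual space $E$ is a set of $m$ lines and each quadruple of $U$ gives a point where two of them meet. These points are distinct, since the quadruples lie in distinct planes.

While some plane or irreducible quadric of the dual space contains more than $\sqrt m$ of the remaining lines, delete those lines and their quadruples. There are at most $\sqrt m$ steps. Consider a step which deletes $k$ lines. Every other remaining line meets the surface in at most two points, so we lose at most $2m$ quadruples with one line on the surface.

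Lines in a dual plane are concurrent chords, the dual of a non-singular quadric is a non-singular quadric, and the lines on a cone meet in only one point. By Lemma~\ref{prune}, we therefore lose at most $\min(k^2,\xi^2n^2)\leqslant\xi nk$ quadruples with both lines on the surface.

By Theorem~\ref{GK}, at most $30m^{3/2}$ quadruples remain at the end. Thus
$$
\beta nm\leqslant|U|\leqslant32m^{3/2}+\xi nm.
$$
This gives $m\geqslant2^{-10}(\beta-\xi)^2n^2$ and the lemma follows.
\end{proof}

\begin{lemma} \label{closed}
Suppose that a set $U\subseteq T$ of positive measure is partitioned so that the part containing $(a,b,c,d)$ is determined by $ab$ and is also determined by $cd$. Then some part has measure at least $2^{-10}\tau(U)^3$.
\end{lemma}

\begin{proof}
The parts $U_i$ have disjoint sets $E_i$ of chords $ab$ and $cd$, and there are at most $n^2$ chords. So $|U_i|/|E_i|\geqslant|U|/n^2$ for some $i$, and we apply Lemma~\ref{expand}.
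\end{proof}

\section{Cuts and split quadruples}

By an {\em absolute value} $\|\cdot\|$ we mean an ultraproduct of non-archimedean absolute values on ${\mathbb C}$ which are trivial on ${\mathbb Q}$. Their residue fields have characteristic zero. We write $x\equiv y$ if $\|x-y\|<\|x\|$.

A {\em cut} is the set of points of $S$ whose $z$-coordinates lie in a given closed disc, or whose $w$-coordinates do. A cut {\em splits} a quadruple if it contains exactly two of its points.

\begin{lemma} \label{disc}
For any absolute value the following hold, as do the same statements for $w$.
\begin{enumerate}
\item[(i)] $\|\lambda_z(a,b,c,d)\|<1$ if and only if some disc separates $\{z_a,z_b\}$ from $\{z_c,z_d\}$.
\item[(ii)] If this is the case on a set $U\subseteq T$ of positive measure, then a single disc serves for a subset of $U$ of positive measure.
\end{enumerate}
\end{lemma}

\begin{proof}
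(i) Write $[pq]=\|z_p-z_q\|$. If a disc contains $z_a,z_b$ and neither of $z_c,z_d$, then $[ab]<\min([ac],[bd])$ and $[cd]\leqslant\max([ac],[bd])$, so $\|\lambda_z\|<1$. Conversely, suppose $\|\lambda_z\|<1$ and, by symmetry, $[ab]\leqslant[cd]$. If one of $[ac],[bd]$ were at most $[ab]$, then the other would be at most $[cd]$, giving $\|\lambda_z\|\geqslant1$. So the smallest disc containing $z_a,z_b$ contains neither $z_c$ nor $z_d$.

(ii) We can assume that on $U$ the separating disc is the smallest one containing $z_a,z_b$. The discs about $z_a$ are nested, so for each $a$ there are at most $\theta n$ points $b$ for which this disc contains at most $\theta n$ points of $S$. By averaging, there is a $p\in S$ such that $z_p$ lies in the disc for a set of quadruples of positive measure.

Let $r(q)$ be $1/n$ times the number of $q'\in S$ with $[pq']\leqslant[pq]$. For these quadruples $\max(r(a),r(b))<\min(r(c),r(d))$. Given $q$, at most $\theta n$ points $q'$ satisfy $0<r(q')-r(q)\leqslant\theta$. So almost always the gap is not infinitesimal, and it contains an ordinary rational number $r_0$. One value of $r_0$ occurs with positive measure, and $\{q \ | \ r(q)\leqslant r_0\}$ is the required cut.
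\end{proof}

We need the following stability statement for Young's inequality. Results of this kind are due to Fournier \cite{Fournier} and to Charalambides and Christ \cite{CC}. There is a proof in the {\sc Appendix}.

\begin{lemma} \label{young}
For every $\beta>0$ there is a $\gamma>0$ with the following property. If $f_1,\ldots,f_4$ are finitely supported probability distributions on a field of characteristic zero and
$$
\sum_{x_1+x_2+x_3+x_4=0}\big(f_1(x_1)f_2(x_2)f_3(x_3)f_4(x_4)\big)^{3/4}\geqslant1-3\gamma,
$$
then each $f_i$ takes a value of at least $1-\beta$.
\end{lemma}

\begin{lemma} \label{nosplit}
For each absolute value, the quadruples of $T$ which are split by some cut form a null set.
\end{lemma}

\begin{proof}
Suppose not. We will reach a contradiction by way of four claims.

After renaming the classes, $\|\lambda_z\|=\|\lambda_w\|<1$ on a set of positive measure. By Lemma~\ref{disc}, there is a set $U_0$ of positive measure such that, in each of the two coordinates, one disc separates $A\cup B$ from $C\cup D$. Here and below, $A,B,C,D$ denote only those points which occur in the set of quadruples under discussion.

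Choose a {\em base} quadruple $(a_0,b_0,c_0,d_0)\in U_0$. Apply M\"obius transformations so that $z=w$ at its four points, with value $0$ at $a_0$ and $\infty$ at $c_0$. Put $(x,y)=(z,w)$ on $A\cup B$ and $(x,y)=(1/z,1/w)$ on $C\cup D$. Lemma~\ref{disc}(i), applied to $(a_0,p,c_0,q)$ in the original coordinates, gives
\begin{equation} \label{small}
\|x_px_q\|<1\quad\text{and}\quad\|y_py_q\|<1,\qquad\text{for }p\in A\cup B,\ q\in C\cup D.
\end{equation}
Let $\sigma_{pq}=(y_p-y_q)/(x_p-x_q)$. The equation $\lambda_z=\lambda_w$ becomes
\begin{equation} \label{slopes}
\sigma_{ab}\sigma_{cd}=\frac{(1-y_ay_c)(1-y_by_d)}{(1-x_ax_c)(1-x_bx_d)}.
\end{equation}

Changing the base to $(a_1,b_1,c_1,d_1)$ replaces $x$ on $A\cup B$ by a multiple of $(x-x_{a_1})/(1-xx_{c_1})$. By (\ref{small}), this multiplies all differences $x_p-x_{p'}$ in $A\cup B$ by one constant, up to $\equiv$. The same is true for $y$ and for $C\cup D$.

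Claim 1. We can replace $U_0$ by a subset of positive measure so that, for any base in $U_0$, we have $\sigma_{ab}\equiv\sigma_{cd}\equiv1$ on $U_0$. We can also arrange that the chords $ab$ satisfy one of the following, possibly after interchanging $A$ and $B$, and likewise for the chords $cd$.
\begin{enumerate}
\item[(I)] There is a $v$ such that $x_a-x_b\equiv v$ for all chords $ab$.
\item[(II)] For each chord $ab$, only $o(n)$ points $a'\in A$ satisfy $\|x_{a'}-x_a\|<\|x_a-x_b\|$.
\end{enumerate}

By (\ref{small}) and (\ref{slopes}), $\sigma_{ab}\sigma_{cd}\equiv1$. By Lemma~\ref{closed}, we can pass to a subset on which $\sigma_{ab}$ and $\sigma_{cd}$ are constant up to $\equiv$. Both are $1$ at the base.

If (II) cannot be arranged, for $A$ or for $B$, then for almost every quadruple the open discs of radius $\|x_a-x_b\|$ about $x_a$ and $x_b$ contain subsets of $A$ and $B$ of positive measure. By averaging, they contain two fixed points $x_{a'}$ and $x_{b'}$ for a set of quadruples of positive measure. On this set (I) holds with $v=x_{a'}-x_{b'}$. We then do the same for $cd$. These properties survive passing to subsets and changing the base, which proves Claim 1.

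For non-empty $U\subseteq U_0$, let $P(U)=|A||B||C||D|$ and $\omega(U)=|U|/P(U)^{3/4}$. Since $|U|$ is at most the product of any three of the class sizes, $\omega(U)\leqslant1$. Let $\omega_*>0$ be the supremum of the standard parts of $\omega(U)$ over the subsets of $U_0$ of positive measure. Put $\beta=\omega_*^4/100$ and let $\gamma<\frac14$ be as in Lemma~\ref{young}.

Claim 2. There are a real number $h$, with $\frac23<h<\frac34$, and a set $U\subseteq U_0$ of positive measure, with $\omega(U)\geqslant(1-2\gamma)\omega_*$, such that the following hold.
\begin{enumerate}
\item[(a)] A subset of $U$ which uses proportions $t_1,\ldots,t_4$ of the four classes of $U$ has size at most $(t_1t_2t_3t_4)^h|U|$.
\item[(b)] Each point of $A$ is in at least $h|U|/|A|$ quadruples of $U$, and likewise for the other classes. For some $\eta$, each chord $ab$ or $cd$ of $U$ is in at least $\eta n$ quadruples of $U$.
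\item[(c)] The chords $ab$ of $U$ form a connected graph, and so do the chords $cd$.
\end{enumerate}

Choose $U_1$ of positive measure with $\omega(U_1)\geqslant(1-\gamma)\omega_*$. Let $\epsilon$ be small and put $h=\frac34-2\epsilon$. Let $U$ be a non-empty subset of $U_1$ which maximises
$$
\Phi(U)=\frac{|U|}{P(U)^h(|E||E'|)^{\epsilon}},
$$
where $E$ and $E'$ are its sets of chords $ab$ and $cd$. For any set of quadruples, $|U|\leqslant|E|(|C||D|)^{1/2}$ and $|U|\leqslant|E'|(|A||B|)^{1/2}$. Hence $\omega^2P\leqslant|E||E'|\leqslant P$, and so
$$
\omega(U)^{1-2\epsilon}P(U)^\epsilon\geqslant\Phi(U)\geqslant\Phi(U_1)\geqslant\omega(U_1)P(U_1)^\epsilon.
$$
Therefore $P(U)/P(U_1)$ is not infinitesimal and $\omega(U)\geqslant\omega(U_1)^{1/(1-2\epsilon)}$. For small $\epsilon$ this gives the required measure and density.

Maximality gives (a). Comparing $U$ with the set obtained by deleting one point or one chord gives (b). If one of the graphs were disconnected, then (a) would give $1\leqslant(t_1t_2)^h+((1-t_1)(1-t_2))^h$ for some $0<t_1,t_2<1$. This is false since $h>\frac12$, and Claim 2 is proven.

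From now on we work in $U$, with a base in $U$.

Claim 3. There is a function $\kappa$ from the chords $ab$ and $cd$ to the residue field, with $\kappa_{ab}+\kappa_{cd}=0$ on $U$. The function $\kappa_{ab}$ takes finitely many values and at least two, each on a set of quadruples of positive measure.

Let $u=y-x$ and let $\pi$ be an element of largest absolute value among the numbers $\sigma_{ab}-1$ and $\sigma_{cd}-1$. By Claim 1, $\|\pi\|<1$. Let $R_1$ and $R_2$ be the maxima of $\|x\|$ on $A\cup B$ and on $C\cup D$. Along a chord $u_p-u_{p'}=(\sigma_{pp'}-1)(x_p-x_{p'})$, and $u$ is zero on the base. By (c) and the ultrametric inequality, $\|u\|\leqslant\|\pi\|R_1$ on $A\cup B$ and $\|u\|\leqslant\|\pi\|R_2$ on $C\cup D$. In particular $\pi\neq0$, since otherwise all quadruples would be in the plane of the conic $z=w$.

By (\ref{small}), $R_1R_2<1$. Hence $\|y_py_q-x_px_q\|<\|\pi\|$ for $p\in A\cup B$ and $q\in C\cup D$. By (\ref{slopes}), $\|\sigma_{ab}\sigma_{cd}-1\|<\|\pi\|$. So if $\kappa$ is the residue of $(\sigma-1)/\pi$, then $\kappa_{ab}+\kappa_{cd}=0$.

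The function $\kappa$ is zero on the base and is not identically zero. A level set of $\kappa_{ab}$ contains every quadruple of $U$ through any of its chords $ab$ or $cd$. By (b) and Lemma~\ref{expand}, it has measure at least $2^{-13}\eta^3$. This proves Claim 3.

Claim 4. There is a function $F$ from $A\cup B$ to the residue field such that, in case (I), $\kappa_{ab}=F(a)+F(b)$ on $U$. In case (II) this holds almost everywhere on $U$, with $F=0$ on $B$. The same is true for $C\cup D$.

In case (I), connectivity gives $\|u\|\leqslant\|\pi v\|$ on $A\cup B$. Take $F$ to be the residue of $u/(\pi v)$ on $A$ and of $-u/(\pi v)$ on $B$.

In case (II), fix $b,b'$ and representatives $k,k'$ of two distinct values of $\kappa$. Consider the points $a$ for which $ab$ and $ab'$ are chords of $U$ with these values. We have
$$
\|(u_a-u_b)/\pi-k(x_a-x_b)\|<\|x_a-x_b\|,
$$
and similarly for $b'$ and $k'$. Subtracting, and using $\|k-k'\|=1$, we get
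$$
\|x_a-\zeta\|<\max(\|x_a-x_b\|,\|x_a-x_{b'}\|),
$$
for some $\zeta$ not depending on $a$. The right-hand side must equal $\max(\|\zeta-x_b\|,\|\zeta-x_{b'}\|)$. So all these points $a$ lie in one of the open discs in (II), and there are $o(n)$ of them.

Hence there are $o(n^3)$ triples $(a,b,b')$ with $\kappa_{ab}\neq\kappa_{ab'}$. Let $F(a)$ be the most frequent value of $\kappa$ at $a$, and suppose that $m_a$ chords $ab$ have another value. Then $\sum m_a^2=o(n^3)$, so $\sum m_a=o(n^2)$. This proves Claim 4.

Let $f_A,\ldots,f_D$ be the distributions of $F$ at a uniformly chosen point of each class.

Suppose first that (II) holds on one side, say for the chords $ab$. Then $F(a)+F(c)+F(d)=0$ almost everywhere on $U$. By (a) and the inequality $(rst)^{2/3}\leqslant\frac13(rs+rt+st)$,
$$
1-o(1)\leqslant\sum_{i+j+k=0}\big(f_A(i)f_C(j)f_D(k)\big)^h\leqslant(\max f_A)^{h-2/3}.
$$
But by Claims 3 and 4, $F$ takes two values on subsets of $A$ of positive measure, a contradiction.

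Now suppose that (I) holds on both sides, so that $F(a)+F(b)+F(c)+F(d)=0$ on $U$. Given $b$, the number of possibilities for $F(a)$ is bounded, by Claim 3. So the quadruples for which $a$ is in a level set of $F$ of size at most $\theta n$ have measure $O(\theta)$, and likewise for the other classes. Almost all of $U$ is therefore covered by sets $V$ of positive measure on which $F(a),F(b),F(c),F(d)$ are constant. Each has $\omega(V)\leqslant\omega_*+o(1)$. Summing over these sets and using $\omega(U)\geqslant(1-2\gamma)\omega_*$, we obtain the hypothesis of Lemma~\ref{young} for $f_A,\ldots,f_D$. So $F$ is constant on each class, apart from a proportion of at most $\beta$ of exceptional points.

Let $N=P(U)^{1/4}$ and $\omega=\omega(U)\geqslant\frac12\omega_*$. Each class has size at most $P(U)/|U|=N/\omega$. By (b), each point is in at least $\frac12\omega^2N^2$ quadruples. At most $3\beta N^2/\omega^2<\frac12\omega^2N^2$ of these have an exceptional point in another class. Hence every point is in a quadruple whose other three points are not exceptional. It follows that $F$ is constant on each class, so $\kappa_{ab}$ is constant, contradicting Claim 3.
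\end{proof}

\section{The majority of a quadruple}

In this section we consider the cuts of all absolute values at once, and identify a cut $\chi$ with its indicator function. Let $T_\chi$ be the set of quadruples with at least three points in $\chi$. By Lemma~\ref{nosplit}, almost every other quadruple has at most one point in $\chi$.

\begin{lemma} \label{limit}
Suppose that a sequence of cuts $\chi_k$ converges weakly in $L^2(\mu)$ to $\phi$. Then, for almost every quadruple, three of $\phi(a),\phi(b),\phi(c),\phi(d)$ are $0$ or three of them are $1$. Consequently, the sets $T_{\chi_k}$ converge in measure.
\end{lemma}

\begin{proof}
Pass to a subsequence so that, for each $x\in\{0,1\}^4$, the indicator of the event $(\chi_k(a),\ldots,\chi_k(d))=x$ converges weakly in $L^2(\tau)$. At almost every quadruple the limits form a probability distribution $\nu$ on $\{0,1\}^4$, which vanishes on vectors of weight two.

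The functions $\chi_k\otimes\chi_k\otimes\chi_k$ converge weakly to $\phi\otimes\phi\otimes\phi$ for the product measure on $S^3$. Taking conditional expectations, they also do so for the Loeb measure. Any three coordinates embed $T$ in $S^3$, preserving measure. So under $\nu$ any three coordinates are independent, with means given by $\phi$.

Let $\nu_0$ be the product distribution with these means. Since $\nu-\nu_0$ has zero marginals on any three coordinates, $\nu(x)=\nu_0(x)-(-1)^{x_1+\cdots+x_4}t$ for some $t$. Hence $\nu_0=t$ on all vectors of weight two. If $t=0$, then three of the means are $0$ or three are $1$. If $t>0$, then the means have a common value $r\in(0,1)$, and $t=r^2(1-r)^2$. As $\nu\geqslant0$, both $r^4$ and $(1-r)^4$ are at least $t$. So $r=\frac12$ and $\nu$ is uniform on the vectors of odd weight.

Suppose that the second case occurs on a set $U_0$ of positive measure, which we may take to be internal. On $U_0$ the indicator of $\chi_k(a)=\chi_k(b)$ tends weakly to $\frac12$, and the measure of the quadruples of even weight tends to zero. For any $j$ we can therefore choose $j$ of the cuts, one after another, with two properties. Each value of the vector $(\chi(a)+\chi(b) \bmod 2)_\chi$ has measure at most $2^{1-j}$ in $U_0$. The set $U\subseteq U_0$ on which all $j$ cuts have odd weight has measure at least $\frac12\tau(U_0)$.

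On $U$ this vector is determined by $ab$ and also by $cd$. For large $j$ this contradicts Lemma~\ref{closed}.

The last assertion follows since $\chi_k\to\phi$ in measure on the set where $\phi$ is $0$ or $1$.
\end{proof}

\begin{lemma} \label{majority}
There is a set $T^*\subseteq T$ of positive measure such that, for every cut $\chi$, either $T^*\cap T_\chi$ or $T^*\setminus T_\chi$ is null.
\end{lemma}

\begin{proof}
By Lemma~\ref{limit} and weak compactness, every sequence of sets $T_\chi$ has a subsequence converging in measure. So there is a countable family ${\mathcal X}$ of cuts whose sets $T_\chi$ are dense among all of them. It is enough to treat the cuts in ${\mathcal X}$. Let ${\mathcal A}$ be the countable algebra generated by ${\mathcal X}$, and let ${\mathcal B}$ be the $\sigma$-algebra it generates.

For a chord $e$, let $\tau_e$ be the uniform Loeb probability measure on the quadruples through $e$. Call $e$ {\em regular} if it is in at least $\eta n$ quadruples for some $\eta$, and each cut of ${\mathcal X}$ splits only a $\tau_e$-null set. Almost every quadruple has six regular chords and is split by no cut of ${\mathcal X}$. The sets $T_k$ below are chosen among these quadruples.

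For a regular chord $e=ab$ and $Y\in{\mathcal A}$, the two measures
$$
X\mapsto\tau_e(c\in X,\ d\in Y)\qquad\text{and}\qquad X\mapsto\tau_e(c\in Y,\ d\in X)
$$
on ${\mathcal B}$ are absolutely continuous with respect to $\mu$. The space of such measures is separable in total variation, and this distance can be computed using only the sets of ${\mathcal A}$. Define the {\em profile} of a quadruple to be the list of these measures, for all $Y\in{\mathcal A}$ and all six chords. The profile is a measurable map to a separable metric space, with the product topology. Fix a profile in the support of its distribution. For $k=1,2,\ldots$, choose a set $T_k$ of positive measure whose profiles are within $1/k$ of this one.

The chords of $T_k$ form six bipartite graphs, one for each pair of classes. Almost every quadruple of $T_k$ has all its chords in components with a vertex set of positive measure, and there are countably many such components. So there is a subset $T_k'$ of positive measure whose chords lie in a single component of each graph. We will show that some $T_k'$ can be taken as $T^*$.

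Otherwise, for each $k$ there is a $\chi_k\in{\mathcal X}$ containing at least three points of one quadruple of $T'_k$ and at most one point of another. There are two classes in which the first quadruple has its points in $\chi_k$ and the second does not. Passing to a subsequence, we can assume that these are $A$ and $B$, and that $\chi_k$ converges weakly to a ${\mathcal B}$-measurable function $\phi$. By connectivity, $T_k$ has chords $e_0,e_1,e_2$ between $A$ and $B$ with exactly $0$, $1$ and $2$ ends in $\chi_k$. Since these are regular, almost every quadruple through them satisfies, respectively,
\begin{equation} \label{three}
\chi_k(c)+\chi_k(d)\leqslant1,\qquad\chi_k(c)=\chi_k(d),\qquad\chi_k(c)+\chi_k(d)\geqslant1.
\end{equation}

Let $\nu_C$ and $\nu_D$ be the distributions of $c$ and $d$, given the chord $ab$, in the fixed profile. Let $X\in{\mathcal A}$. As $k\to\infty$, the profiles converge in total variation and $\chi_k$ converges weakly. So
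$$
\tau_{e_i}(c\in X\cap\chi_k)\to I=\int_X\phi\,d\nu_C\qquad\text{and}\qquad\tau_{e_i}(c\in X,\ d\in\chi_k)\to I',
$$
where $I'$ does not depend on $i$. By (\ref{three}), $I=I'$ and $I+I'=\nu_C(X)$. As this holds for all $X\in{\mathcal A}$, we have $\phi=\frac12$ almost everywhere for $\nu_C$. In the same way, $\phi=\frac12$ almost everywhere for $\nu_D$.

For large $k$, each chord $e=ab$ of $T_k$ therefore has $\tau_e(\phi(c)=\phi(d)=\frac12)>\frac12$. Hence $\phi(c)=\phi(d)=\frac12$ on a set of quadruples of positive measure, contradicting Lemma~\ref{limit}.
\end{proof}

\section{The weak structure theorem} \label{weakproof}

\begin{lemma} \label{normalise}
For each absolute value there is a positive function $f$ on $S$ such that $\|s_{pq}\|=f(p)f(q)$ for all six chords of almost every quadruple of $T^*$.
\end{lemma}

\begin{proof}
Choose a disc of least radius containing at least three $z$-coordinates of more than half of the quadruples of $T^*$. An affine change of coordinate, which multiplies all slopes by one constant, makes this the unit disc. By Lemma~\ref{majority}, it contains at least three points of almost every quadruple of $T^*$.

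The points of $S$ in one residue class of the unit disc form a cut given by a disc of smaller radius. By Lemmas~\ref{nosplit} and \ref{majority}, only a null set of quadruples of $T^*$ have two or more points in it. The residue classes with at most $\theta n$ points account together for at most $\theta n^3$ such quadruples, and there are finitely many others. So almost every quadruple of $T^*$ has no two points in the same residue class and at most one point outside the disc. Its chords satisfy
$$
\|z_p-z_q\|=\max(1,\|z_p\|)\max(1,\|z_q\|).
$$
The same argument applies to $w$, and we divide one formula by the other.
\end{proof}

\begin{proof} (of Theorem~\ref{weak})

The null set in Lemma~\ref{normalise} depends on the absolute value. We begin by constructing sets $U$, $U'$ and $R$ which do not.

Repeatedly deleting chords which are in fewer than $\eta n$ quadruples, for a small $\eta$, we obtain a set $U\subseteq T^*$ of positive measure, each of whose chords is in at least $\eta n$ of its quadruples.

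Let $U'$ consist of those quadruples of $U$ in which any three points $p,q,r$ have the following property. There are at least $\theta n^2$ pairs $(q',r')$, from the classes of $q$ and $r$, such that each of the triples $pqr'$, $pq'r'$ and $pq'r$ lies in a quadruple of $U$. Fix $p$ and two classes, and suppose that $tn^2$ pairs $qr$ fail this condition. By Cauchy--Schwarz they form at least $t^4n^4$ four-cycles, possibly degenerate, so $t^4\leqslant t\theta$. Hence $U'$ has positive measure if $\theta$ is small.

Let $H$ be the $3$-uniform hypergraph of triples contained in quadruples of $U'$. These quadruples are edge-disjoint tetrahedra of $H$. The removal lemma of Frankl and R\"odl \cite{FR} states that a $3$-uniform hypergraph on at most $n$ vertices with $o(n^4)$ tetrahedra can be made free of tetrahedra by deleting $o(n^3)$ edges. So $H$ has $\Omega(n^4)$ tetrahedra.

An {\em extension} of a tetrahedron $(a,b,c,d)$ is a quadruple $(a',b',c',d')\in A\times B\times C\times D$ such that every element of $\{a,a'\}\times\cdots\times\{d,d'\}$ is a tetrahedron. By four applications of Cauchy--Schwarz, there is a $\beta$ and a set $R$ of at least $\beta n^4$ tetrahedra, each with at least $\beta n^4$ extensions.

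Now fix an absolute value and let $G(p,q)=\log(\|s_{pq}\|/f(p)f(q))$, with $f$ as in Lemma~\ref{normalise}. By (\ref{angles}), every quadruple of $T$ satisfies
\begin{equation} \label{G}
G(a,b)+G(c,d)=G(a,c)+G(b,d)=G(a,d)+G(b,c).
\end{equation}
By Lemma~\ref{normalise}, $G$ is non-zero on at most $\xi^2n^2$ chords of $U$, for some positive infinitesimal $\xi$. Call a point {\em bad} if it is on more than $\xi n$ of these chords, and {\em good} otherwise. There are $o(n)$ bad points.

Claim 1. $G$ is zero on every chord of $U$ with two good ends.

Let $E$ be the set of chords $ab$ and $cd$ for which this fails. If $ab\in E$, then all but $o(n)$ of the quadruples of $U$ through $ab$ have $c$ and $d$ good and $G(a,c)=G(b,d)=0$. For these, $cd\in E$ by (\ref{G}). The same holds with $ab$ and $cd$ interchanged. So at least $\frac14\eta n|E|$ quadruples have both chords in $E$. If $E$ is non-empty, then Lemma~\ref{expand} implies that these have positive measure, although there are at most $n|E|=o(n^3)$ of them. The other chords are treated in the same way.

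Claim 2. If $p,p_1,q,r$ are the points of a quadruple of $U'$, in any order, and $q$ and $r$ are good, then $G(p,q)=G(p,r)$ and $G(p,p_1)=G(p,q)+G(p_1,q)$.

If a quadruple of $U$ contains $p$ and its other three points are good, then by Claim 1 and (\ref{G}), $G(p,\cdot)$ has the same value at these three points. Consider the $\theta n^2$ pairs $(q',r')$ in the definition of $U'$. Since three points determine a quadruple, for all but $o(n^2)$ pairs the points $q'$, $r'$ and the fourth points of the three quadruples are good. Then
$$
G(p,q)=G(p,r')=G(p,q')=G(p,r).
$$
Likewise $G(p_1,q)=G(p_1,r)$. The second equation now follows from (\ref{G}), since $G(q,r)=0$.

Claim 3. Every element of $R$ satisfies (\ref{G}).

For all but $o(n^4)$ extensions, the four primed points are good, and so is the fourth point of the quadruple of $U'$ through any of the triples involving a primed point. Choose such an extension. For an unprimed point $p$, let $g(p)=G(p,q')$, where $q'$ is a primed point of another class. By the first equation of Claim 2, this does not depend on $q'$. For two unprimed points $p,p_1$, take $q'$ in a third class. The second equation of Claim 2 gives $G(p,p_1)=g(p)+g(p_1)$, and Claim 3 follows.

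Let $(a,b,c,d)\in R$. By Claim 3, the two ratios in (\ref{ratios}), $r_1$ and $r_2$ say, have absolute value $1$ for every absolute value. If $t\in{\mathbb C}$ is transcendental, then the $t$-adic absolute value on ${\mathbb Q}(t)$ extends to ${\mathbb C}$ and has $\|t\|\neq1$. So in almost every factor of the ultraproduct, $r_1$ and $r_2$ are algebraic. They satisfy
$$
1-r_1\lambda_z=r_2(1-\lambda_z).
$$
Since $a,b,c$ lie in a quadruple of $T$, the cross-ratio $\lambda_z$ is transcendental. Therefore $r_1=r_2=1$ and $a,b,c,d$ are co-planar.

As $|R|\geqslant\beta n^4$, there are at least $\frac12\beta n^3$ triples $(a,b,c)$ of $H$ whose plane contains at least $\frac12\beta n$ points of $S$. These planes are distinct, because the triples come from distinct quadruples of $T$. But three points of $S$ lie in only one plane, so only $O(\beta^{-3})$ planes contain so many points. This contradiction completes the proof.
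\end{proof}

\section{The main structure theorem}

We now return to finite sets.

\begin{lemma} \label{finite}
Let $\delta$, $\alpha$ and $n_0$ be as in Theorem~\ref{weak}. For every $N$ there is a finite set $\Lambda\subset{\mathbb C}$ such that, for $n_0\leqslant n\leqslant N$, Theorem~\ref{weak} remains true when ``generic'' is replaced by ``with no cross-ratio in $\Lambda$''.
\end{lemma}

\begin{proof}
There are finitely many possibilities for the hypergraph $T$. For each, the coordinates $(z_p,w_p)$ for which the conclusion fails form a constructible set defined over ${\mathbb Q}$. Write it as a finite union of locally closed sets which are irreducible over ${\mathbb Q}$. Each has a complex point which is generic over ${\mathbb Q}$. By Theorem~\ref{weak}, some cross-ratio of $T$ is algebraic at this point, so it is a root of one polynomial over ${\mathbb Q}$ throughout that set. Let $\Lambda$ consist of the roots of these polynomials.
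\end{proof}

\begin{lemma} \label{pairs}
In a set of at most $L$ points, consider the conics and quartics containing at least $h$ and fewer than $K$ of the points, where $h^2\geqslant100L$. At most $KL$ pairs of points lie together on one of these curves.
\end{lemma}

\begin{proof}
It suffices to show that the numbers of points on the curves sum to at most $2L$. Otherwise, a minimal family with sum greater than $2L$ has $k\leqslant3L/h$ members. Two curves share at most $16$ points, so this family covers more than $2L-8k^2>L$ points.
\end{proof}

We use the hierarchical cuttings of Chazelle \cite{Chazelle}. A {\em cell} is an intersection of at most four closed half-spaces, with non-empty interior. No general position is needed in the following statement, since one can perturb the planes and take a limit.

\begin{theorem} \label{cutting}
There are constants $\rho>1$ and $C_0$ with the following property. Given $n$ planes in ${\mathbb R}^3$ and $J$ with $\rho^J\leqslant n$, there are sets of cells $\Xi_0=\{{\mathbb R}^3\},\Xi_1,\ldots,\Xi_J$, each covering ${\mathbb R}^3$, with $|\Xi_j|\leqslant C_0\rho^{3j}$. The interior of a cell of $\Xi_j$ meets at most $n/\rho^j$ of the planes, and each cell of $\Xi_{j+1}$ is contained in a cell of $\Xi_j$.
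\end{theorem}

\begin{proof} (of Theorem~\ref{planes})

Let $T$ be any system on $S$. We first show that, for a suitable $\alpha$, all but $\frac13\epsilon n^3$ of its quadruples lie on a quartic, or two on each of two conics, where these curves contain at least $\alpha n$ points of $S$ and do not lie in the plane of the quadruple.

Let $\delta$ be small and let $\alpha_0$ and $n_0$ be given by Theorem~\ref{weak}. Let $M\geqslant\max(n_0,16)$ be large and let $\Lambda$ be given by Lemma~\ref{finite}, with $N=2\rho M$. By Lemma~\ref{rare}, after discarding $O(|\Lambda|n^{17/6})$ quadruples, $T$ has no cross-ratio in $\Lambda$.

In the dual space each point $p\in S$ is a plane $p^*$ and the plane of each quadruple is a point. Choose a generic affine chart and apply Theorem~\ref{cutting}, with $J$ the largest integer for which $n/\rho^J\geqslant M$.

For a cell $\Delta$, let $S(\Delta)$ be the set of $p\in S$ such that $p^*$ meets $\Delta$ in more than one point. Such a plane meets the interior of $\Delta$ or contains an edge or a facet. No three of the planes contain a line, so for $\Delta\in\Xi_j$,
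$$
|S(\Delta)|\leqslant n/\rho^j+16\leqslant L_j,\qquad\text{where }L_j=2n/\rho^j.
$$
Assign to each quadruple a chain of cells $\Delta_J\subseteq\cdots\subseteq\Delta_0$ containing its dual point. Discard the quadruple if this point is a vertex of $\Delta_J$, which loses $O(n^3/M^3)$ quadruples. Each remaining quadruple is contained in $S(\Delta_J)\subseteq\cdots\subseteq S(\Delta_0)=S$.

Consider the quadruples assigned to one cell $\Delta\in\Xi_J$. By repeated use of Lemma~\ref{finite}, all but $\delta L_J^3$ of them lie on one of at most $1/\alpha_0$ curves $Q\cap Q'$, where $Q'\neq Q$ is a quadric. Discard the others. Discard also those with a point on a component of one of these curves containing fewer than $L_J^{3/4}$ points of $S(\Delta)$, and those whose plane contains a conic component. Over all cells we lose
$$
O(\delta n^3+\alpha_0^{-1}M^{-1/4}n^3)
$$
quadruples. A line of $Q$ contains at most one point of $S$, and $Q\cap Q'$ has degree at most four. So, by B\'ezout's theorem, each remaining quadruple lies on a quartic or has two points on each of two conics. Each of these curves contains at least $L_J^{3/4}$ points of $S(\Delta_J)$. It is real, since it shares more than $16$ points with its conjugate.

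We now move up the chain. Suppose that one of the curves of a quadruple contains fewer than $L_j^{3/4}$ points of $S(\Delta_j)$ for some $j$, and take $j$ as large as possible. Then it contains at least $L_{j+1}^{3/4}$ points of $S(\Delta_j)$, and it contains two points of the quadruple. By Lemma~\ref{pairs}, there are at most $L_j^{7/4}$ such pairs of points in $S(\Delta_j)$, and each is in at most $L_j$ quadruples within $S(\Delta_j)$. The number of quadruples of this kind is therefore at most
$$
\sum_{j<J}C_0\rho^{3j}L_j^{11/4}=8C_0n^3\sum_{j<J}L_j^{-1/4}=O(M^{-1/4}n^3).
$$
After discarding them, all the curves contain at least $L_0^{3/4}$ points of $S$. By Lemma~\ref{pairs} again, those with fewer than $\alpha n$ points account for at most $2\alpha n^3$ quadruples. Choosing $\delta$ and $\alpha$ small, then $M$ large and then $n$ large, proves the assertion about $T$.

In each plane incident with at least four points of $S$, list these points as $p_1,p_2,\ldots$ Apply the assertion to the system of quadruples $(p_1,p_2,p_3,p_4)$, and to the system of quadruples $(p_1,p_2,p_3,p_5)$ from the planes with a fifth point. Only $O(1/\alpha)$ conics and quartics contain $\alpha n$ points of $S$. So $O(1/\alpha^2)$ points lie on two of them, and we exclude the $O(n^2/\alpha^2)$ spanned planes through these points.

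Suppose that a remaining plane has a fifth point and is exceptional for neither system. Then both of its quadruples lie on the same curves, namely those through $p_1,p_2,p_3$. These have total degree four and do not lie in the plane, yet they meet it in five points, which is impossible.
\end{proof}

\section{Ordinary circles}

\begin{proof} (of Theorem~\ref{sharp})

Let $\epsilon>0$. We count the triples of $S$ whose circle is not ordinary.

By the Szemer\'edi--Trotter theorem \cite{SzT}, $n$ points span $O(n^2/k^3+n/k)$ lines with at least $k$ points. Inverting in each point of $S$ and summing over dyadic values of $k$, we see that $O(\epsilon n^3)$ triples lie on circles with between $1/\epsilon$ and $\epsilon n$ points.

Apply Theorem~\ref{main} with $\epsilon^4$ in place of $\epsilon$, and assume, as we may, that $\alpha\leqslant\epsilon$. The exceptional circles with at most $1/\epsilon$ points contain at most $\epsilon n^3$ triples. So all but $O(\epsilon n^3)$ of the triples being counted have at least two points on a circle or quartic containing at least $\alpha n$ points of $S$.

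Let these curves contain $x_1n,x_2n,\ldots$ points. There are $O(1/\alpha)$ of them and $\sum x_i\leqslant1+o(1)$. The proportion of triples with at least two points on the $i$-th curve is $3x_i^2-2x_i^3+o(1)$. Since $x_i\leqslant x\leqslant\frac12$ and $3t-2t^2$ is increasing on $[0,\frac12]$,
$$
\sum_i(3x_i^2-2x_i^3)\leqslant3x-2x^2+o(1).
$$
Hence $S$ spans at least $(1-3x+2x^2-O(\epsilon)-o(1))\binom n3$ ordinary circles. As $\epsilon$ is arbitrary, this is the stated bound. The concentric polygons of Section~\ref{examples} show that it is sharp for $x=1/k$.
\end{proof}

\section*{Appendix}

\begin{proof} (of Lemma~\ref{young})

Applying a ${\mathbb Q}$-linear map which is injective on the span of the supports, we can assume that the field is ${\mathbb R}$. On the hyperplane $x_1+\cdots+x_4=0$, define probability distributions $\nu_i(x)=\prod_{j\neq i}f_j(x_j)$. The sum in the statement is $\sum(\nu_1\nu_2\nu_3\nu_4)^{1/4}$. By Cauchy--Schwarz, $\sum(\nu_i\nu_j)^{1/2}\geqslant1-6\gamma$ for all $i\neq j$. Hence $\nu_i$ and $\nu_j$ are within $O(\sqrt\gamma)$ in total variation.

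Let $\hat f_i(t)=\sum_xf_i(x)e^{\mathrm{i}tx}$. Comparing the distributions of $x_i$ under $\nu_i$ and $\nu_j$ gives, uniformly in $t$,
$$
|\hat f_i(t)|=\prod_{j\neq i}|\hat f_j(t)|+O(\sqrt\gamma).
$$
Let $M(t)$ and $m(t)$ be the largest and smallest of the four numbers $|\hat f_i(t)|$. Then
$$
M\leqslant mM^2+O(\sqrt\gamma)\leqslant M^3+O(\sqrt\gamma),
$$
so $M(t)$ is always within $O(\sqrt\gamma)$ of $0$ or of $1$. Since $M$ is continuous and $M(0)=1$, for small $\gamma$ it is always near $1$. The same inequality then gives $m(t)\geqslant1-O(\sqrt\gamma)$ for all $t$. The mean value of $|\hat f_i|^2$ over ${\mathbb R}$ is $\sum_xf_i(x)^2\leqslant\max f_i$, so $\max f_i\geqslant1-O(\sqrt\gamma)$.
\end{proof}

\end{document}
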